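\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Rigidity Theorems for Tangent Maps into Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a second gap problem for
singularities of harmonic maps. We obtain a gap for the first Jacobi
eigenvalue of harmonic maps between spheres, and we prove that every
nonconstant minimizing tangent map $\R^5\to S^4$ or $\R^6\to S^5$ is
$x/|x|$ up to an orthogonal transformation. Stability is enough for the proof.
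\end{abstract}

\maketitle

\section{Introduction}

Near a singular point, an energy minimizing map is modeled on a tangent map,
that is, a minimizing map which is homogeneous of degree zero \cite{SU1}.
The basic example is $x/|x|:\R^{n+1}\to S^n$, which is minimizing for all
$n\ge2$ \cite{BCL,Lin}. The rigidity problem asks whether it is the only
nonconstant tangent map $\R^{n+1}\to S^n$, up to $O(n+1)$.

Brezis--Coron--Lieb \cite{BCL} gave an affirmative answer for $n=2$ in 1986,
and Nakajima \cite{N} did so for $n=3$ in 2006. For $n\ge7$ the answer is
negative, because of the equator map of J\"ager--Kaul \cite{JK}. To our
knowledge the cases $n=4,5,6$ have remained open. Improving the work of
Schoen--Uhlenbeck \cite{SU2}, Lin--Wang \cite{LW} showed that $5$ and $6$ are
the lowest dimensions in which stable stationary maps into $S^4$ and $S^5$,
respectively, can be singular. So the cases $n=4,5$ concern the first
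singularities for these targets.

In this paper we settle both cases. We show in Theorem \ref{main} that the
answer is affirmative for $n=4$ and $n=5$, even if the map is only assumed
to be stable and stationary. In particular, all singularities of minimizing
maps $B^5\to S^4$ and $B^6\to S^5$ have degree $\pm1$. We do not settle the
case $n=6$.

We treat the question as a second gap problem. Let $\mu(\vp)$ be the first
Jacobi eigenvalue of a nonconstant harmonic map $\vp:S^n\to S^k$, $n\ge3$.
The first gap is the inequality $\mu(\vp)\le2-n$ \cite{X,E}, and an isometry
of $S^n$ attains it. In Theorem \ref{gap} we prove that every other such map
with $k\ge n$ satisfies $\mu(\vp)<2-n-\frac14$. This is exactly the amount
needed for $n=4$. For $n=5$ the gap must have length $1$, and we reach this
in Theorem \ref{five}.

The second gap viewpoint follows the theorem of Ding--Xin \cite{DX} for
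self-shrinkers, which develops the method of Peng--Terng \cite{PT}. There a
term without sign is controlled by an integral identity coming from a
divergence-free tensor, and this identity is combined with the basic
inequalities through free parameters. Here the stress-energy tensor of
Baird--Eells \cite{BE} plays a similar role, in Lemma \ref{weight}.
The variations we use are classical. Conformal fields of the domain were used
by Xin \cite{X} and El Soufi \cite{E}, and those of the target by Leung
\cite{Le} and Schoen--Uhlenbeck \cite{SU2}. The two families coincide for an
isometry, and we test with their differences. A comparison of two explicit
families also occurs in Perdomo's work \cite{Pe} on the index of minimal
hypersurfaces.

The paper is arranged as follows. Notation and basic formulas are in \S2.
In \S3 we prove the gap theorem in arbitrary dimension. In \S4 we enlarge the
gap for $n=5$ and classify the tangent maps.

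\section{Preliminaries}

Let $k\ge n\ge3$, and let $\vp:S^n\to S^k\subset\R^{k+1}$ be a smooth
nonconstant harmonic map. Thus
$$\Delta\vp=-e\vp,\qquad e=|\n\vp|^2.$$
Unless a domain is indicated, integrals are taken over $S^n$ with the volume
normalized to be $1$. A variation field is a smooth map $W:S^n\to\R^{k+1}$
with $W\cdot\vp=0$. The first Jacobi eigenvalue is
$$\mu(\vp)=\inf_{W\not\equiv0}\frac{\int(|\n W|^2-e|W|^2)}{\int|W|^2},$$
where $\n$ acts on the Euclidean components.

The cone $u(x)=\vp(x/|x|)$ is called stable if
$\int_{\R^{n+1}}(|\n V|^2-|\n u|^2|V|^2)\ge0$ for all smooth $V$ with compact
support in $\R^{n+1}\setminus\{0\}$ and $V\cdot u=0$. Taking
$V=f(|x|)W(x/|x|)$ and using the sharpness of Hardy's inequality, we see that
stability implies
\begin{equation}\label{hardy}
\mu(\vp)\ge-\frac{(n-1)^2}4.
\end{equation}

Fix $0<\gamma\le1$, and set
$$h=n-2+\gamma,\qquad Q(V,W)=\int\big(\n V\cdot\n W+(h-e)V\cdot W\big).$$
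We write $Q(W)=Q(W,W)$. The condition $\mu(\vp)\ge-h$ means that $Q\ge0$ on
variation fields.

For a coordinate function $x_a$ on $S^n$, put $\p_af=\n f\cdot\n x_a$. Then
$\p u/\p x_a=|x|^{-1}\p_a\vp$. Differentiating the equation of $u$ shows that
$(\Delta+e)\p_a\vp-(n-2)\p_a\vp$ is parallel to $\vp$. Also
$(\Delta+e)K\vp=0$ for every skew-symmetric matrix $K$. Hence, for every
variation field $W$,
\begin{equation}\label{eig}
Q(\p_a\vp,W)=\gamma\int\p_a\vp\cdot W,\qquad Q(K\vp,W)=h\int K\vp\cdot W.
\end{equation}
Since $h\ne\gamma$, it follows that $Q(K\vp,\p_a\vp)=0$.

Let $v=\int\vp$, $M=|v|^2$ and $\la=1-M>0$. Expanding in spherical harmonics,
we write
$$\vp=v+\sqrt\la\,(Bx+y),$$
where $B$ is a constant matrix and $y$ contains only degrees $l\ge2$. Choose
orthonormal bases $\{e_a\}$ of $\R^{n+1}$ and $\{\ep_a\}$ of $\R^{k+1}$ with
$Be_a=b_a\ep_a$ and $b_a\ge0$. All components refer to these bases. Set
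$b_a=0$ for $a>n+1$, and
$$\beta_a=b_a^2,\qquad N=\int|y|^2,\qquad d=\int(|\n y|^2-n|y|^2).$$
The eigenvalue in degree $l$ is $l(l+n-1)$, and $\int|Bx+y|^2=1$. Therefore
\begin{equation}\label{basic}
d\ge(n+2)N,\qquad\sum_a\beta_a=(n+1)(1-N),\qquad\int e=\la(n+d).
\end{equation}

For $a\le n+1$ let $\Gamma_a=\int|\p_a\vp|^2$, so that
$\sum_a\Gamma_a=\int e$. Put $f=v+\sqrt\la\,y$. Then
$$\p_a\vp+x_a\vp=\sqrt\la\,Be_a+(\p_af+x_af),\qquad
\int(\p_af+x_af)=(n+1)\int x_af=0.$$
We square the first identity, integrate, and use $\vp\cdot\p_a\vp=0$. With
$T_a=\int|\p_af+x_af|^2\ge0$ this gives
\begin{equation}\label{Ga}
\Gamma_a=\la\beta_a+T_a-\frac1{n+1},\qquad\sum_aT_a=\la\big(d+(n+1)N\big)+M.
\end{equation}

The stress-energy tensor $e\,g_{ij}-2\n_i\vp\cdot\n_j\vp$ is divergence free,
because $\Delta\vp\cdot\n_i\vp=0$. Let $Y=\sum_aD_ax_a^2$ with
$\sum_aD_a=0$. Then $\n^2Y=2\sum_aD_a\,dx_a\otimes dx_a-2Yg$ and
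$\Delta Y=-2(n+1)Y$. Pairing the tensor with $\n^2Y$ and integrating, we get
\begin{equation}\label{stress}
(n-1)\int eY=-2\sum_aD_a\Gamma_a.
\end{equation}

Next, for $1\le a\le k+1$ consider the variation fields
$$P_a=\ep_a-\vp_a\vp,\qquad K_a\vp=(\vp\cdot v)\ep_a-\vp_av.$$
We have $|P_a|^2=1-\vp_a^2$ and $|\n P_a|^2=|\n\vp_a|^2+e\vp_a^2$. The
harmonic map equation gives $\int e\vp_a^2=\int|\n\vp_a|^2$. So, for any smooth
function $\psi$,
\begin{align}
Q(P_a)&=h-\int e+\int(3|\n\vp_a|^2-h\vp_a^2),\label{QP}\\
\sum_aQ(\psi P_a)&=k\int(|\n\psi|^2+h\psi^2)-(k-2)\int e\psi^2.\label{Qpsi}
\end{align}
The matrix $K_a$ is skew-symmetric, and
\begin{equation}\label{K}
|K_a\vp|^2\le M-v_a^2,\qquad P_a\cdot K_a\vp=\vp\cdot v-\vp_av_a.
\end{equation}

Finally, define
$$\alpha=\frac{2n+2-\gamma}{n+1},\qquad\sigma=2-\gamma+d,$$
$$R_a=\int(3|\n y_a|^2-hy_a^2)\ge0,\qquad H_a=\alpha\beta_a-\sigma+R_a,$$
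and the sums
$$R=\sum_{a\le k+1}R_a,\qquad R'=\sum_{a\le n+1}R_a,\qquad
H=\sum_{a\le n+1}H_a.$$
By \eqref{basic},
\begin{equation}\label{RH}
R=3d+(2n+2-\gamma)N\le5d,\qquad H=n\gamma-(n-2)d-(R-R').
\end{equation}

\begin{lem}\label{one}
Suppose $Q\ge0$. Then $H_a\ge0$ for all $a$, and $R-R'\ge(k-n)\sigma$.
For $a\le n+1$ and $c\in\R$,
\begin{equation}\label{quad}
H_a-\frac{2n\gamma}{n+1}\,b_ac+\gamma\Gamma_ac^2\ge0.
\end{equation}
If in addition $d=0$, then $k=n$ and $\vp$ is an isometry.
\end{lem}
\begin{proof}
Let $X_a=P_a-K_a\vp$. By \eqref{eig}, \eqref{basic}, \eqref{QP} and \eqref{K},
$$0\le Q(X_a)\le Q(P_a)-h(M-v_a^2)=\la H_a.$$
For $a>n+1$ this says $R_a\ge\sigma$. For $a\le n+1$ we have
$$Q(X_a,\p_a\vp)=\gamma\int\p_a\vp_a=\frac{n\gamma}{n+1}\sqrt\la\,b_a,$$
so \eqref{quad} follows from $Q(X_a-\sqrt\la\,c\,\p_a\vp)\ge0$.

If $d=0$, then $y=0$ and $R=0$, hence $k=n$. The even part of the identity
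$|v+\sqrt\la\,Bx|^2=1$ shows that $B$ is orthogonal. The odd part gives
$B^Tv=0$. Thus $v=0$ and $\vp=Bx$.
\end{proof}

\section{Rigidity results in Arbitrary Dimension}

We first combine the inequalities \eqref{quad} into a single one.

\begin{lem}\label{sum}
Suppose that $Q\ge0$ and $j:=n+1-R'/\sigma>0$. Then $H>0$ and
\begin{equation}\label{I}
j+\frac{\sigma j^2}H\le\frac{\alpha(n+1)^2}{\gamma n^2}\,(n+d).
\end{equation}
\end{lem}
\begin{proof}
The discriminant of \eqref{quad} is nonpositive, that is,
\begin{equation}\label{disc}
\frac{\gamma n^2}{(n+1)^2}\,\beta_a\le H_a\Gamma_a.
\end{equation}
Let $r_a=1-R_a/\sigma\le1$ and $J=\{a\le n+1:r_a>0\}$. Then
$\sum_Jr_a\ge j>0$. For $a\in J$ we have $\alpha\beta_a=H_a+\sigma r_a>0$, so
$H_a>0$ by \eqref{disc}. Moreover,
$$r_a+\frac{\sigma r_a^2}{H_a}\le1+\frac{\sigma r_a}{H_a}
=\frac{\alpha\beta_a}{H_a}\le\frac{\alpha(n+1)^2}{\gamma n^2}\,\Gamma_a.$$
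Now sum over $J$, and use the Cauchy--Schwarz inequality together with
$\sum_JH_a\le H$ and $\sum_a\Gamma_a\le n+d$.
\end{proof}

\begin{thm}\label{gap}
Let $\vp:S^n\to S^k$ be a smooth nonconstant harmonic map, $k\ge n\ge3$. If
$\mu(\vp)\ge2-n-\frac14$, then $k=n$ and $\vp$ is an isometry.
\end{thm}
\begin{proof}
Take $\gamma=\frac14$, so that $Q\ge0$ and $\sigma=\frac74+d$. Put
$\kappa=4(n-2)/n$. By \eqref{RH} and Lemma \ref{one},
$$0\le H\le\frac n4(1-\kappa d).$$
Hence $d\le\frac34$ and $R'/\sigma\le5d/\sigma\le\frac32$. So Lemma \ref{sum}
applies, and in particular $\kappa d<1$. We have
$$j\ge n+1-\frac{20}7d,\qquad
\sigma j^2\ge(n+1)^2\sigma-2(n+1)R'\ge p+qd,$$
where $p=\frac74(n+1)^2$ and $q=(n+1)^2-10(n+1)$. Since
$$q+\kappa p=\Big(8-\frac{14}n\Big)(n+1)^2-10(n+1)>0,$$
we obtain
$$\frac n4\cdot\frac{\sigma j^2}H\ge\frac{p+qd}{1-\kappa d}
=p+\frac{(q+\kappa p)d}{1-\kappa d}\ge p+(q+\kappa p)d.$$
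Multiplying \eqref{I} by $n/4$ and using $\alpha<2$ now gives
$$\frac{n(n+1)}4-\frac{5n}7d+p+(q+\kappa p)d
\le\alpha(n+1)^2+\frac{2(n+1)^2}n\,d.$$
The terms without $d$ cancel, and what remains is
$$\Big[\Big(8-\frac{16}n\Big)(n+1)^2-10(n+1)-\frac{5n}7\Big]d\le0.$$
The bracket equals $\frac{11}{21}$ for $n=3$. For $n\ge4$ it exceeds
$4(n+1)^2-11(n+1)>0$. Thus $d=0$, and Lemma \ref{one} finishes the proof.
\end{proof}

\begin{rmk}
For $n=3,4$ the hypothesis follows from \eqref{hardy}, and for $n=3$ we
recover Nakajima's theorem. The condition $k\ge n$ cannot be dropped, since the
cone over the Hopf map $S^3\to S^2$ is minimizing \cite{CG}.
\end{rmk}

\section{Rigidity results for $n=5$}

Until the end of the proof of Theorem \ref{five} we assume that $n=5$ and
$\mu(\vp)\ge-4$. We take $\gamma=1$ and $h=4$, so $Q\ge0$. The formulas of
\S2 give
\begin{equation}\label{n5}
\alpha=\frac{11}6,\quad\sigma=1+d,\quad N\le\frac d7,\quad
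R=3d+11N\le\frac{32}7d,\quad d\le\frac53,
\end{equation}
where the last bound comes from $0\le H\le5-3d$.

We begin by excluding larger targets. For $k\ge10$ this is due to Lin--Wang
\cite{LW}. As far as we recall, the remaining cases were announced by X.~Li
\cite{Li}, and we claim no priority for them.

\begin{pro}\label{k5}
We have $k=5$.
\end{pro}
\begin{proof}
Suppose $k\ge6$. Then $R-R'\ge\sigma$ by Lemma \ref{one}. From
$\sigma\le R\le\frac{32}7d$ we get $d\ge\frac7{25}$. From \eqref{RH} we get
$0\le H\le4-4d$, so $d\le1$ and $j\ge7-R/\sigma\ge\frac{33}7$. By Lemma
\ref{sum}, $d<1$ and
$$\frac{66}{25}(5+d)\ge\frac{33}7+\frac{1089}{196}\cdot\frac{1+d}{1-d}
>4.7+5.5\Big(1+\frac{25}9d\Big).$$
This forces $d<\frac14$, a contradiction.
\end{proof}

From now on all indices run from $1$ to $6$. Let
$$A_a=\beta_a-(1-N),\qquad|A|^2=\sum_aA_a^2,\qquad\beta^*=\max_a\beta_a.$$
Thus $\sum_aA_a=0$, and $A$ is the traceless part of $B^TB$. It can be
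estimated as follows.

\begin{lem}\label{anis}
We have
$$\la|A|^2\le24.4\,\frac{d^2}\sigma+\frac35M,\qquad
\la\beta^*\le\sigma\Big(1+\frac{23}{14}d\Big).$$
\end{lem}
\begin{proof}
Put $s=\sqrt\sigma\in[1,2)$, $\theta=d/s$ and $w_a=s-\beta_a$. Take $c=b_a$ in
\eqref{quad} and insert \eqref{Ga}. Since $\la\le1$, we get
$$w_a(s+\beta_a)=\sigma-\beta_a^2\le R_a+\beta_aT_a.$$
Recall that $R\le\frac{32}7s\theta$ and $\sum_aT_a\le d+6N+M$, where
$d+6N\le\frac{13}7d\le\frac{32}7\theta$. If $w_a>0$, then $\beta_a<s$, and so
$$w_a\le\rho:=\frac{32}7\theta+\frac M2\qquad\text{and}\qquad
w_a\le\frac{R_a}s+\frac{T_a}2.$$
Hence the sum $U$ of the positive $w_a$ satisfies
$$U\le\frac{3d+11N}s+\frac{d+6N+M}2\le\rho+\frac{13}{14}d.$$
Each positive $w_a$ is at most $\rho$, and $\frac{13}{14}d\le\rho$. By
convexity, the sum of their squares is at most $\rho^2+(\frac{13}{14}d)^2$.

Let $\omega=\sum_aw_a=6(s-1+N)$. The absolute values of the negative $w_a$ add
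up to
\begin{align*}
U-\omega&\le\frac{3d+11N}s+\frac d2-3N-\frac{6d}{1+s}+\frac M2\\
&\le\Big(\frac{32}7+\frac s{14}-\frac{6s}{1+s}\Big)\theta+\frac M2
\le\frac{23}{14}\theta+\frac M2.
\end{align*}
Here we used $N\le d/7$, and then the fact that the coefficient of $\theta$
decreases on $[1,2]$. In particular
$\beta^*\le s+\frac{23}{14}\theta+\frac M2$. Multiplying by $\la=1-M$ gives
$\la\beta^*\le s+\frac{23}{14}\theta$, which implies the second assertion.

Next, $|A|^2=\sum_aw_a^2-\omega^2/6$ and $\omega\ge6d/(1+s)\ge3\theta$. Also
$d^2\le\frac83\theta^2$. Therefore
\begin{align*}
|A|^2&\le\Big(\frac{32}7\theta+\frac M2\Big)^2
+\Big(\frac{23}{14}\theta+\frac M2\Big)^2
+\Big(\frac{169}{196}\cdot\frac83-\frac32\Big)\theta^2\\
&\le24.4\,\theta^2+\frac{87}{14}M\theta+\frac{M^2}2.
\end{align*}
It follows that
$$\la|A|^2\le24.4\,\theta^2
+M\Big(\frac{87}{14}\theta-24.4\,\theta^2+\frac{\la M}2\Big).$$
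The last bracket is at most $\frac25+\frac18<\frac35$.
\end{proof}

We now test in all directions at once, with coefficients proportional to $b_a$.
This produces the term $\sum_aA_a\Gamma_a$, which has no sign. We remove it by
the stress-energy identity \eqref{stress}, through the choice of a weight.
Let $N_3$ denote the squared $L^2$ norm of the degree $3$ part of $y$.

\begin{lem}\label{weight}
With $t=1/\sigma$,
\begin{multline}\label{II}
(1-N)(5+9d)t^2+3d-5+\frac12t^2M\\
\le t^2\Big(\frac{10}{27}t^2+\frac d{17}\Big)\la|A|^2
+\frac{49}8t^3\la\beta^*N_3.
\end{multline}
\end{lem}
\begin{proof}
Set
$$c_a=t\sqrt\la\,b_a,\qquad D_a=-\frac{t^2\la}3A_a,\qquad
Y=\sum_aD_ax_a^2,\qquad\psi=1+Y.$$
On $S^5$ we have $\Delta Y=-12Y$ and
$$\int Y^2=\frac1{24}\sum_aD_a^2=\frac{t^4\la^2|A|^2}{216}.$$
We expand the inequality
\begin{equation}\label{test}
0\le\sum_aQ(\psi P_a-K_a\vp-c_a\p_a\vp)
\end{equation}
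by means of \eqref{eig}.

By \eqref{stress}, $6\int eY=t^2\la\sum_aA_a\Gamma_a$. On the other hand,
$$\sum_ac_a^2Q(\p_a\vp)=t^2\la\sum_aA_a\Gamma_a+t^2\la(1-N)\int e.$$
Thus \eqref{Qpsi} and $\psi^2\ge1+2Y$ give
\begin{multline}\label{t1}
\sum_a\big(Q(\psi P_a)+c_a^2Q(\p_a\vp)\big)\\
\le20+\frac{10}{27}t^4\la^2|A|^2-3\la(5+d)+t^2\la^2(1-N)(5+d).
\end{multline}
By \eqref{K},
\begin{equation}\label{t2}
\sum_a\big(Q(K_a\vp)-2Q(\psi P_a,K_a\vp)\big)
\le-20M-40\sqrt\la\,v\cdot\int Yy.
\end{equation}
For the last cross term, note that
$\p_a\vp_a=\sqrt\la\,(b_a(1-x_a^2)+\p_ay_a)$ and $\p_aY=2D_ax_a-2x_aY$. Since
$y$ is orthogonal to linear functions, integration by parts gives
$\int\psi\,\p_ay_a=7\int x_aYy_a$. Hence
\begin{equation}\label{t3}
\sum_ac_aQ(\psi P_a,\p_a\vp)
=t\la\Big(5(1-N)+\frac{t^2\la|A|^2}{72}+7\int YBx\cdot y\Big).
\end{equation}

Insert \eqref{t1}--\eqref{t3} into \eqref{test} and divide by $\la$. We use
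$t^2(5+d)-10t=-(5+9d)t^2$, and also $(1-N)(5+d)\ge5$, which follows from
\eqref{n5}. The result is
\begin{multline}\label{t4}
(1-N)(5+9d)t^2+3d-5+5t^2M\\
\le\Big(\frac{10}{27}t^4-\frac{t^3}{36}\Big)\la|A|^2
+14t\Big|\int YBx\cdot y\Big|+\frac{40}{\sqrt\la}\Big|v\cdot\int Yy\Big|.
\end{multline}

It remains to estimate the last two terms. The degree $1$ part of $x_aY$ is
$D_ax_a/4$, and the rest $Z_a$ has degree $3$. Therefore
$\sum_a\int Z_a^2=\frac34\int Y^2$, and
$$14t\Big|\int YBx\cdot y\Big|\le14t^3\la|A|\sqrt{\frac{\beta^*N_3}{288}}
\le\frac{t^3}{36}\la|A|^2+\frac{49}8t^3\la\beta^*N_3.$$
Similarly,
$$\frac{40}{\sqrt\la}\Big|v\cdot\int Yy\Big|
\le\frac{40\,t^2}{\sqrt{216}}\sqrt{MN\la|A|^2}
\le\frac92t^2M+\frac{100}{243}t^2N\la|A|^2.$$
Since $\frac{100}{243}N\le\frac{100}{1701}d\le\frac d{17}$, \eqref{II} follows
from \eqref{t4}.
\end{proof}

We can now prove the larger gap.

\begin{thm}\label{five}
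Let $\vp:S^5\to S^k$, $k\ge5$, be a smooth nonconstant harmonic map. If
$\mu(\vp)\ge-4$, then $k=5$ and $\vp$ is an isometry.
\end{thm}
\begin{proof}
By Proposition \ref{k5} and Lemma \ref{one}, it suffices to prove $d=0$.
The eigenvalues in degrees $2$ and $3$ are $12$ and $21$, so $d\ge7N+9N_3$.
Equivalently,
$$1-N\ge1-\frac d7+\frac97N_3.$$
By Lemma \ref{anis},
$$\frac{49}8t^3\la\beta^*\le\frac{49}8\Big(1+\frac{23}{14}d\Big)t^2
\le\frac97(5+9d)t^2.$$
Thus the term with $N_3$ in \eqref{II} is absorbed by the left hand side.
Next we insert the bound for $\la|A|^2$ from Lemma \ref{anis}. Because
$\frac{10}{27}t^2+\frac d{17}<\frac12$, the resulting term with $M$ is absorbed
as well. We are left with
$$\Big(1-\frac d7\Big)\frac{5+9d}{\sigma^2}+3d-5
\le24.4\,\frac{d^2}{\sigma^3}\Big(\frac{10}{27\sigma^2}+\frac d{17}\Big).$$

Suppose $d>0$. We use $5+9d=5\sigma^2-d(1+5d)$ and
$\frac1{17}<\frac{10}{27}\cdot\frac16$, and divide by $d$. This gives
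\begin{equation}\label{last}
\frac{16}7\le\frac{(7-d)(1+5d)}{7\sigma^2}
+\frac{244}{27}\Big(\frac d{\sigma^5}+\frac{d^2}{6\sigma^3}\Big).
\end{equation}
The first term on the right is less than $\frac{29}{20}$, since
$$203\sigma^2-20(7-d)(1+5d)=63-274d+303d^2$$
has negative discriminant. The bracket in \eqref{last} is at most $\frac1{11}$.
Indeed,
$$\sigma^5-11d-\frac{11}6d^2\sigma^2
=1-6d+\frac{49}6d^2+\frac{19}3d^3+\frac{19}6d^4+d^5$$
is nonnegative for $d\le\frac16$, and is at least $(1-3d)^2$ for $d\ge\frac16$.
Therefore \eqref{last} yields
$$2.28<\frac{16}7\le\frac{29}{20}+\frac{244}{297}<2.28,$$
a contradiction. Hence $d=0$.
\end{proof}

To pass to tangent maps we quote three known results.
\begin{enumerate}
\item[(a)] For $n=4,5$, the singular set of a stable stationary harmonic map
from an $m$-dimensional domain into $S^n$ has Hausdorff dimension at most
$m-n-1$ \cite{LW}. Minimizing maps are stable and stationary.
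\item[(b)] At a singular point of a minimizing map, tangent maps exist. They
are nonconstant, minimizing and homogeneous of degree zero \cite{SU1,S2}.
\item[(c)] If the target is analytic and one of these tangent maps is smooth
off the origin, then it is the only one. The rescaled maps then converge to it
in $C^2$ on compact sets not containing the origin \cite{S1,S2}.
\end{enumerate}

\begin{thm}\label{main}
Let $n=4$ or $n=5$.

{\rm(i)} Let $u:\R^{n+1}\to S^n$ be a nonconstant stable stationary harmonic
map which is homogeneous of degree zero. Then $u(x)=Ox/|x|$ for some
$O\in O(n+1)$.

{\rm(ii)} Let $u:\Omega\to S^n$ be energy minimizing on an open set
$\Omega\subset\R^{n+1}$. Then every singular point of $u$ is isolated and has
degree $\pm1$. The tangent map there is unique and has the form $Ox/|x|$.
\end{thm}
\begin{proof}
(i) The singular set of $u$ is invariant under dilations, and by (a) it
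contains no ray. So $\vp=u|_{S^n}$ is a smooth nonconstant harmonic map. By
\eqref{hardy}, $\mu(\vp)\ge-\frac94$ if $n=4$, and $\mu(\vp)\ge-4$ if $n=5$.
Theorems \ref{gap} and \ref{five}, respectively, show that $\vp$ is an
isometry.

(ii) By (b) and (i), a tangent map at a singular point has the form $Ox/|x|$.
By (c) it is unique, the point is isolated, and the degree of $u$ on small
spheres around it is $\det O$.
\end{proof}

\begin{rmk}
Statement (i) is false for $n\ge7$, even for minimizing maps. Following
\cite{JK}, let $x'$ be the projection of $x$ onto $\R^7$, and let
$u=x'/|x'|\in S^6\subset S^n$. If $u+w$ is a competitor, then
$2u\cdot w=-|w|^2$, and the difference of the energies is
$$\int_{\R^{n+1}}\Big(|\n w|^2-\frac6{|x'|^2}|w|^2\Big).$$
This is nonnegative by Hardy's inequality, as $6<\frac{25}4$. Thus $n=6$ is the
only undecided case. It would require a gap of length $\frac94$, which our
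estimates do not give.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BE} P. Baird and J. Eells, \emph{A conservation law for harmonic
maps}, Lecture Notes in Math. 894, Springer, 1981, 1--25.

\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, \emph{Harmonic maps with
defects}, Comm. Math. Phys. 107 (1986), 649--705.

\bibitem{CG} J.-M. Coron and R. Gulliver, \emph{Minimizing $p$-harmonic maps
into spheres}, J. Reine Angew. Math. 401 (1989), 82--100.

\bibitem{DX} Q. Ding and Y. L. Xin, \emph{The rigidity theorems of
self-shrinkers}, Trans. Amer. Math. Soc. 366 (2014), 5067--5085.

\bibitem{E} A. El Soufi, \emph{Indice de Morse des applications harmoniques de
la sph\`ere}, Compositio Math. 95 (1995), 343--362.

\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps
from a ball into a sphere and the regularity problem for weak solutions of
elliptic systems}, J. Reine Angew. Math. 343 (1983), 146--161.

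\bibitem{Le} P. F. Leung, \emph{On the stability of harmonic maps}, Lecture
Notes in Math. 949, Springer, 1982, 122--129.

\bibitem{Li} X. Li, \emph{Optimal regularity of stable harmonic maps to
spheres}, preprint (cited from memory; not used in the proofs).

\bibitem{Lin} F.-H. Lin, \emph{A remark on the map $x/|x|$}, C. R. Acad. Sci.
Paris S\'er. I Math. 305 (1987), 529--531.

\bibitem{LW} F.-H. Lin and C.-Y. Wang, \emph{Stable stationary harmonic maps to
spheres}, Acta Math. Sin. (Engl. Ser.) 22 (2006), 319--330.

\bibitem{N} T. Nakajima, \emph{Stability and singularities of harmonic maps
into $3$-spheres}, Nonlinear Anal. 64 (2006), 1401--1438.

\bibitem{PT} C. K. Peng and C. L. Terng, \emph{The scalar curvature of minimal
hypersurfaces in spheres}, Math. Ann. 266 (1983), 105--113.

\bibitem{Pe} O. Perdomo, \emph{Low index minimal hypersurfaces of spheres},
Asian J. Math. 5 (2001), 741--749.

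\bibitem{SU1} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for
harmonic maps}, J. Differential Geom. 17 (1982), 307--335.

\bibitem{SU2} R. Schoen and K. Uhlenbeck, \emph{Regularity of minimizing
harmonic maps into the sphere}, Invent. Math. 78 (1984), 89--100.

\bibitem{S1} L. Simon, \emph{Asymptotics for a class of non-linear evolution
equations, with applications to geometric problems}, Ann. of Math. 118 (1983),
525--571.

\bibitem{S2} L. Simon, \emph{Theorems on Regularity and Singularity of Energy
Minimizing Maps}, Birkh\"auser, 1996.

\bibitem{X} Y. L. Xin, \emph{Some results on stable harmonic maps}, Duke Math.
J. 47 (1980), 609--613.

\end{thebibliography}

\end{document}
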